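\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\proof{\smallskip\noindent {\it Proof: \ }}
\def\endproof{\hfill$\square$\medskip}
\def\Z{\mathbb{Z}}
\DeclareMathOperator{\lk}{lk}

\title{Flag spheres and pseudomanifolds with bounded $\gamma_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Flag triangulations with a prescribed value of
$\gamma_2=f_1-(2d-3)f_0+2d(d-2)$ are considered. It is proved that for all
$d\geq 3$ and all $g$, the flag normal $(d-1)$-pseudomanifolds with
$\gamma_2=g$ are obtained from finitely many of them by splitting vertices
along octahedral spheres. Hence, in every dimension, only finitely many minimal
flag spheres, and only finitely many PL types of flag manifolds, have
$\gamma_2\leq g$. The key estimate is that a complex that cannot be reduced
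further has no induced path on $10\gamma_2+8$ vertices. The proof is
elementary. Along the way it shows that $\gamma_2\geq 0$, and that for $g=0$
the finite list consists of the octahedral sphere alone.
\end{abstract}

\section{Introduction}

This paper is about flag triangulations whose number of edges is close to the
smallest possible. We show that once the dimension and the excess number of
edges are fixed, all such triangulations arise from a finite list by repeating
one local operation.

A simplicial complex is {\em flag} if its faces are the cliques of its graph.
Flagness forces many faces. Among flag $(d-1)$-spheres, the boundary of the
cross-polytope, or {\em octahedral sphere}, has the smallest face numbers
\cite{Mesh} and $h$-numbers \cite{Ath}; Goff, Klee, and Novik \cite{GKN}
extended these results to complexes without large missing faces. When the number
of vertices $f_0$ is also given, the number of edges $f_1$ is governed by
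$$
\gamma_2(\Delta):=f_1(\Delta)-(2d-3)f_0(\Delta)+2d(d-2).
$$
Gal \cite{Gal} conjectured that flag homology spheres satisfy $\gamma_2\geq 0$.
By \cite[Prop.~3.2]{Nevo}, this inequality yields the sharp lower bounds on all
face numbers that are discussed in \cite[Section 4]{GKN}. For $d=4$ it is a
theorem of Davis and Okun \cite{DO}, proved with $\ell^2$-homology, and the case
$d=5$ follows from it \cite{Gal}. For recent partial results in higher
dimensions see \cite{BGG,NZ}.

The structural side of the problem concerns edge contractions. An edge can be
contracted without losing flagness exactly when it lies in no induced 4-cycle,
and a complex with no such edge is called {\em minimal}. If the link of the
contracted edge is octahedral, then $\gamma_2$ does not change. Lutz and Nevo
\cite[Conjecture 6.1]{LN} conjectured that contractions of this kind reduce
every flag sphere with $\gamma_2=0$ to the octahedral sphere. For positive
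$\gamma_2$ new minimal spheres appear. Venturello \cite{Ven} found a minimal
3-sphere with $\gamma_2=1$ (see also \cite{LW}), and in each dimension at least
five there are infinitely many minimal spheres, an observation of Adiprasito
recorded in \cite{AOS}.

Our main result, Theorem \ref{main}, treats all values of $\gamma_2$ and all
dimensions at once. It applies to flag normal pseudomanifolds, and so to all
flag homology spheres and connected homology manifolds. It says that such a
complex has a contractible edge with an octahedral link as soon as it contains
an induced path on $10\gamma_2+8$ vertices. Consequently it can be contracted,
keeping $\gamma_2$ fixed, to a complex whose size is bounded in terms of $d$ and
$\gamma_2$. The inequality $\gamma_2\geq 0$ and the case $\gamma_2=0$ are needed
in the argument, and we prove them in full in Theorems \ref{lbt} and \ref{zero}.

Two earlier finiteness theorems are closely related. For surfaces,
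$\gamma_2=6-3\chi$ is a topological invariant, and our result is a variant of
the finiteness of irreducible triangulations \cite{BE,MN}; see \cite{DFM} for
the best bounds there. In higher dimensions, Swartz \cite{Sw} proved that only
finitely many PL manifolds of a given dimension have a triangulation with
$g_2=f_1-df_0+\binom{d+1}{2}$ below a given bound. Theorem \ref{main} contains
the flag analog of this statement. It does not follow from \cite{Sw}, since for
$d\geq 4$ and fixed $\gamma_2$ the number $g_2$ grows linearly with $f_0$.

The method is to move a minimal separator across the complex and count the edges
it passes. Counting along a growing subcomplex goes back to Barnette \cite{Bar},
and the passage from one minimal separator to the next is standard in graph
theory \cite{Esc,KK}. We show that each move has a nonnegative integer cost, and
that the total cost is at most $2\gamma_2$. Any sequence of moves of cost zero
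can then be cut out of the complex and completed to an extremal pseudomanifold,
in which contractible edges are easy to find.

Section 2 collects definitions and three basic lemmas. Section 3 contains the
edge count, and Section 4 analyzes the case of equality. The finiteness theorem
is proved in Section 5.

\section{Preliminaries}

General background can be found in \cite{St96}. All our complexes are finite and
flag. We describe them by their graphs, and we identify a set of vertices with
the subcomplex it induces. For a set of vertices $Y$, let $N(Y)$ be the set of
vertices outside $Y$ that have a neighbor in $Y$, and let $N[Y]=Y\cup N(Y)$. Let
$m(Y)$ be the number of edges with at least one endpoint in $Y$, and let $c(Y)$
be the number of components of $Y$. A subscript indicates the ambient complex
when needed. Connected sets are nonempty. The link $\lk F$ of a face is induced
by the common neighbors of its vertices. For a vertex $v$ of $\Delta$ we put
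$I_v:=\Delta-N[v]$.

The {\em octahedral $(d-1)$-sphere} has $2d$ vertices, each with exactly one
non-neighbor, its {\em antipode}. A {\em normal $0$-pseudomanifold} is a pair of
points. For $d\geq 2$, a {\em normal $(d-1)$-pseudomanifold} is a connected
complex all of whose vertex links are normal $(d-2)$-pseudomanifolds. From now
on, {\em pseudomanifold} means flag normal pseudomanifold.

In a pseudomanifold each ridge lies in two facets, and any two facets are joined
by a sequence of facets in which consecutive ones share a ridge. So the only
nonzero top-dimensional cycle with coefficients in $\Z/2$ is the sum of all
facets. In particular, every vertex has a non-neighbor, and a proper induced
subcomplex contains no nonzero top-dimensional cycle.

Three operations produce new pseudomanifolds from old ones, as one sees by
induction on links. The first is the suspension. The second is the
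{\em subdivision} of an edge $ab$, which replaces this edge by a new vertex
adjacent to $a$, $b$, and their common neighbors. For the third, let
$w_1\in\Gamma_1$ and $w_2\in\Gamma_2$ be vertices whose links are identified
with the same complex $E$. The {\em connected sum} $\Gamma_1\#\Gamma_2$ is the
union of $\Gamma_1-w_1$ and $\Gamma_2-w_2$ along $E$.

In the next three lemmas $\Delta$ is a $(d-1)$-pseudomanifold and $d\geq 2$.
Part 2 of the first lemma combines results of \cite{Ath} and \cite{Mesh}.

\begin{lemma}\label{sep}
Suppose that $\Delta-Z$ is disconnected.
\begin{enumerate}
\item $Z$ is neither a cone nor a proper induced subcomplex of a
$(d-2)$-pseudomanifold.
\item $|Z|\geq 2d-2$, and if equality holds then $Z$ is an octahedral sphere.
\item If $z\in Z$ has neighbors in two components of $\Delta-Z$, then it has at
least $2d-4$ neighbors in $Z$. If it has exactly $2d-4$, they form an octahedral
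sphere.
\end{enumerate}
\end{lemma}

\proof The boundary of the sum of all facets meeting one component of $\Delta-Z$
is a cycle in $Z$. If it bounded in $Z$, we would get a nonzero $(d-1)$-cycle
missing another component. So $\tilde H_{d-2}(Z;\Z/2)\neq 0$, which gives Part 1.

We prove Parts 2 and 3 by induction on $d$. Part 3 is trivial for $d=2$, and for
$d\geq 3$ it is Part 2 applied to $\lk z$. For Part 2 we may assume that $Z$ is
an inclusion-minimal separating set. Then each $z\in Z$ has at least $2d-4$
neighbors in $Z$ by Part 3, and at least one non-neighbor in $Z$ by Part 1. The
assertion follows.
\endproof

If $A$ is a set of vertices, we write $\widehat A$ for the complex obtained from
$N[A]$ by adding a new vertex adjacent exactly to $N(A)$.

\begin{lemma}\label{cut}
Suppose that $E\subset\Delta$ induces a $(d-2)$-pseudomanifold and that
$\Delta-E$ is disconnected. Then $\Delta-E$ has exactly two components. Each
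component $A$ satisfies $N(A)=E$, and $\widehat A$ is a $(d-1)$-pseudomanifold.
In particular, $I_v$ is connected and $N(I_v)=N(v)$ for every vertex $v$.
\end{lemma}

\proof The case $d=2$ is clear, so let $d\geq 3$. Lemma \ref{sep}(1) gives
$N(A)=E$ for every component $A$. Thus for $s\in E$, every component meets
$\lk s$. By induction on $d$, the complex $\lk s-E$ has exactly two components.
Hence so does $\Delta-E$, and the link of $s$ in $\widehat A$ is a
pseudomanifold. The other vertex links of $\widehat A$ are $E$ and vertex links
of $\Delta$.
\endproof

We write $\Delta/xy$ for the complex whose graph is obtained by contracting the
edge $xy$.

\begin{lemma}\label{contract}
If the edge $xy$ lies in no induced 4-cycle, then $\Delta/xy$ is a
$(d-1)$-pseudomanifold, and
$\gamma_2(\Delta)-\gamma_2(\Delta/xy)=f_0(\lk xy)-(2d-4)$.
\end{lemma}

\proof No edge joins $N(x)\setminus N[y]$ to $N(y)\setminus N[x]$, so
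$E=N(\{x,y\})$ is the pseudomanifold $\lk x\,\#\lk y$. Take
$a\in N(x)\setminus N[y]$. A non-neighbor of $x$ in $\lk a$ lies outside
$E\cup\{x,y\}$. So $\Delta-E$ has a second component $A$, and
$\Delta/xy=\widehat A$ by Lemma \ref{cut}. The contraction removes one vertex
and $1+f_0(\lk xy)$ edges.
\endproof

Call an edge {\em reducible} if it lies in no induced 4-cycle and its link is an
octahedral $(d-3)$-sphere. (For $d=2$ the second condition is vacuous.)
Contracting a reducible edge preserves $\gamma_2$. The inverse operation splits
a vertex along an octahedral sphere that separates its link.

\section{Counting edges along separators}

Throughout this section $\Delta$ is a $(d-1)$-pseudomanifold, and for the rest
of the paper $k:=2d-3$. If $J$ is connected and $C$ is a component of
$\Delta-N[J]$, define
$$
\Phi(J,C):=m(J)-k(|J|-1)-|N(C)|.
$$

\begin{theorem}\label{lbt}
Let $d\geq 2$.
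\begin{enumerate}
\item $\Phi(J,C)\geq 0$ for all such $J$ and $C$.
\item If $d\geq 3$, then for every vertex $v$,
$$\gamma_2(\Delta)=\gamma_2(\lk v)+\Phi(I_v,\{v\})\geq\gamma_2(\lk v)\geq 0.$$
\end{enumerate}
\end{theorem}

Since $|N(C)|\geq k+1$ by Lemma \ref{sep}, applying Part 1 to the components of
a set $Y$ gives
\begin{equation}\label{weak}
m(Y)\geq k|Y|+c(Y)\quad\mbox{whenever } N[Y]\neq\Delta.
\end{equation}

The proof compares $J$ with a slightly smaller set. Let $d\geq 3$ and $S=N(C)$.
Let $J'$ be a connected subset of $J$ that is maximal subject to
$S\not\subseteq N(J')$. Let $C'$ be the component of $\Delta-N[J']$ containing
$C$, and put
$$
S'=N(C'),\qquad X=N(J')\cap J,\qquad T=S\setminus N(J').
$$
We call the passage from $(J,C)$ to $(J',C')$ a {\em step}. Both $X$ and $T$ are
nonempty. By the maximality of $J'$, {\em every vertex of $X$ is adjacent to
every vertex of $T$}. Since $T\subseteq C'$, it follows that
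\begin{equation}\label{sprime}
X\cup(S\setminus T)\subseteq S'\subseteq N(J').
\end{equation}

\begin{lemma}\label{step}
Every step satisfies $\Phi(J,C)\geq\Phi(J',C')$. If equality holds, then
$J=J'\cup X$, and $|X|=1$ or $|T|=1$. Moreover, in that case:
\begin{enumerate}
\item if $X=\{x\}$, then $N(x)\cap S'$ is an octahedral $(d-3)$-sphere;
\item if $T=\{t\}$, then $X=N(t)\cap J$, the set $X$ is connected,
$N(X)\subseteq J'\cup N[t]$, and $m_{\lk t}(X)=(k-2)|X|+1$.
\end{enumerate}
\end{lemma}

{\medskip\noindent {\it Proof of Theorem \ref{lbt} and Lemma \ref{step}: \ }}
We prove Part 1 of the theorem and the lemma together, by induction on $d$ and
then on $|J|$. If $d=2$, then $J$ is a path in a cycle and $\Phi(J,C)=0$. The
case $|J|=1$ is also clear. So let $d\geq 3$ and $|J|\geq 2$. By Lemma
\ref{sep}(1), no vertex of $J$ is adjacent to all of $S$. Thus a step exists,
and it suffices to prove the lemma. Put $\delta=\Phi(J,C)-\Phi(J',C')$. By
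(\ref{sprime}),
\begin{equation}\label{delta}
\delta\geq m(J)-m(J')-k|J\setminus J'|+|X|-|T|.
\end{equation}
We estimate $m(J)-m(J')$ in two ways.

\smallskip\noindent{\bf First count.} Let $P=J\setminus(J'\cup X)$. Consider the
edges meeting $P$, the edges of $S'$ meeting $X$, and the edges between $X$ and
$T$. These families are disjoint, and none of their edges meets $J'$. By Lemma
\ref{sep}(3), each $x\in X$ has $k-1+a_x$ neighbors in $S'$, where $a_x\geq 0$.
Using (\ref{weak}) for $P$, we get
$$
m(J)-m(J')\geq k|P|+c(P)+\sum_{x\in X}(k-1+a_x)-\binom{|X|}{2}+|X||T|.
$$
Hence
\begin{equation}\label{first}
\delta\geq c(P)+\sum_{x\in X}a_x+(|X|-1)\Big(|T|-\frac{|X|}{2}\Big).
\end{equation}

\smallskip\noindent{\bf Second count.} Fix $t\in T$ and let
$W=N(t)\cap J\supseteq X$. One component of $J\setminus W$ is $J'$; call the
others $J_1,\ldots,J_r$. Call an edge a {\em chord} if it joins $W$ to a vertex
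outside $J\cup N[t]$. The edges that meet $J$ but not $J'$ are of four kinds:
edges of $\lk t$ meeting $W$, edges from $t$ to $W$, chords, and edges meeting
some $J_i$.

The vertex $t$ has a neighbor in $C$, and this neighbor is not in $N[W]$. So
(\ref{weak}) applies to $W$ in $\lk t$, and
$$
m_{\lk t}(W)=(k-2)|W|+\epsilon,\quad\mbox{where } \epsilon\geq c(W)\geq 1.
$$

Next, let $q_i$ be the number of vertices of $W\cap N(J_i)$ that lie on no
chord. Let $C_i$ be the component of $\Delta-N[J_i]$ containing $C$, and let
$S_i=N(C_i)$. As $t\in C_i$, we have $W\cap N(J_i)\subseteq S_i$. The neighbors
of $t$ in $C$ are not in $S_i$, so by Lemma \ref{sep}(1) some $y\in S_i$ is not
adjacent to $t$. Since $N(J_i)\cap J\subseteq W$, this $y$ lies outside
$J\cup N[t]$. By Lemma \ref{sep}(3), $y$ and its neighbors account for at least
$k$ vertices of $S_i$. None of them is counted by $q_i$, because every edge from
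$y$ to $W$ is a chord. So $|S_i|\geq k+q_i$, and the inductive hypothesis gives
$m(J_i)\geq k|J_i|+q_i$.

Let $Q$ be the set of vertices of $W$ with a neighbor outside $J'\cup N[t]$.
Each of them lies on a chord or is counted by some $q_i$. Therefore
$$
m(J)-m(J')\geq (k-1)|W|+\epsilon+k\sum_i|J_i|+|Q|.
$$
For every $x\in W$, the vertex $t$ has a non-neighbor in $\lk x$. Thus
$W\setminus X\subseteq Q$, and (\ref{delta}) gives
\begin{equation}\label{second}
\delta\geq\epsilon+|Q\cap X|-|T|.
\end{equation}
If $T$ contains a second vertex $t'$, then $X\subseteq Q$. Indeed, let $x\in X$.
If $t'$ is not adjacent to $t$, then $t'$ is a neighbor of $x$ outside
$J'\cup N[t]$. Otherwise take a non-neighbor of $t$ in $\lk xt'$; it is not in
$J'$, since it is adjacent to $t'$.

\smallskip\noindent{\bf Conclusion.} Suppose that $|X|,|T|\geq 2$. Then
$\delta>0$, by (\ref{first}) if $|X|\leq|T|$ and by (\ref{second}) if
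$|X|\geq|T|$.

If $X=\{x\}$, then $\delta\geq 0$ by (\ref{first}). Equality forces
$P=\emptyset$ and $a_x=0$, and Lemma \ref{sep}(3) gives assertion 1.

If $T=\{t\}$, then $\delta\geq 0$ by (\ref{second}). Equality forces
$\epsilon=1$ and $Q\cap X=\emptyset$; in particular $W$ is connected. Let $xx'$
be an edge of $W$ with $x\in X$, and let $y$ be a non-neighbor of $t$ in
$\lk xx'$. As $x\notin Q$, we have $y\in J'$, and so $x'\in X$. Thus $W=X$. Any
$J_i$ would now be adjacent to a vertex of $X$, which would then lie in $Q$. So
$J=J'\cup X$, and assertion 2 holds.

This proves the lemma and Part 1. For the identity in Part 2, substitute
$f_0(\Delta)=f_0(\lk v)+1+|I_v|$ and $f_1(\Delta)=f_1(\lk v)+f_0(\lk v)+m(I_v)$.
The inequalities follow by induction on $d$, since cycles have $\gamma_2=0$.
\endproof

A {\em cut} is an ordered pair $(J,C)$ of disjoint connected sets with no edges
between them and with $N(J)=N(C)$. This common set is the {\em separator} of the
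cut. For a cut we abbreviate $\Phi(J,C)$ and $\Phi(C,J)$ to $\Phi(J)$ and
$\Phi(C)$. We write $(J'',C'')\preceq(J,C)$ if $J''\subseteq J$ and
$C''\supseteq C$.

\begin{lemma}\label{chain}
Let $d\geq 3$.
\begin{enumerate}
\item A step from a cut $(J,C)$ leads to a cut $(J',C')\preceq(J,C)$ with
separator $S'=X\cup(S\setminus T)$. The passage from $(C',J')$ to $(C,J)$ is
also a step, with the roles of $X$ and $T$ exchanged.
\item If $(J'',C'')\preceq(J,C)$, then some sequence of steps leads from $(J,C)$
to $(J'',C'')$. Hence $\Phi(J'')\leq\Phi(J)$ and $\Phi(C'')\geq\Phi(C)$.
\item Every cut satisfies $0\leq\Phi(J),\Phi(C)\leq\gamma_2(\Delta)$.
\end{enumerate}
\end{lemma}

\proof Since $N(J)=S$, we have $N(J')=X\cup(S\setminus T)$, and this equals $S'$
by (\ref{sprime}). The set $C$ is adjacent to all of $S'$ except $X$. Any larger
connected subset of $C'$ contains a vertex of $T$, and so is adjacent to all of
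$S'$. This proves Part 1.

In Part 2, if $S\subseteq N(J'')$, then $C''=C$ and so $J''=J$. Otherwise choose
a step with $J'\supseteq J''$. Then $(J'',C'')\preceq(J',C')$, and we repeat.
The inequalities follow from Part 1 and Lemma \ref{step}.

For Part 3, note that $(J,C)\preceq(I_v,\{v\})$ for $v\in C$, and use Theorem
\ref{lbt}. The bound for $\Phi(C)$ follows by symmetry.
\endproof

\section{The case of equality}

Here we locate reducible edges under the assumption that $\Phi(I_v)=0$. The main
theorem needs the local information in Lemma \ref{root}. The same lemma gives
the following statement, conjectured for spheres in \cite{LN}.

\begin{theorem}\label{zero}
Let $d\geq 3$. A $(d-1)$-pseudomanifold has $\gamma_2=0$ if and only if
successive contractions of reducible edges turn it into the octahedral sphere.
\end{theorem}

In the next two lemmas $\Gamma$ is a $(d-1)$-pseudomanifold, $d\geq 3$, and $v$
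is a vertex with $\Phi(I_v)=0$.

\begin{lemma}\label{equator}
If $(J,C)$ is a cut of $\Gamma$ with $v\in C$, then $\Phi(J)=0$ and the
separator of the cut is a $(d-2)$-pseudomanifold.
\end{lemma}

\proof By Lemma \ref{chain}, the cut is reached from $(I_v,\{v\})$ by steps for
which equality holds in Lemma \ref{step}. So it suffices to show that if the
separator $S$ before such a step is a pseudomanifold, then so is the separator
$S'$ after it. By Lemma \ref{cut} we may replace $\Gamma$ by $\widehat J$, and
so assume that $S=\lk v$.

If $T=\{t\}$, then $\lk t$ consists of $v$, $\lk vt$, and $X$, and no edge joins
$X$ to $S\setminus N[t]$. Hence $S'=\lk v\,\#\lk t$.

If $X=\{x\}$, let $E$ be the octahedral sphere $N(x)\cap S'$. For $t\in T$, the
only non-neighbor of $v$ in $\lk t$ is $x$. By Lemma \ref{cut} applied to
$\lk t$, the vertex $x$ is adjacent to all of $N(t)\cap S$. Thus
$N_S(T)\subseteq E$. The set $R=S\setminus(T\cup E)$ is nonempty, since $S'$ is
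not a cone. So $E$ separates $S$, and by Lemma \ref{cut} the complex
$S'=R\cup E\cup\{x\}$ is a pseudomanifold.
\endproof

\begin{lemma}\label{root}
If $|I_v|\geq 2$ and $u\in I_v$, then $I_v$ contains a reducible edge of one of
the following two kinds:
\begin{enumerate}
\item an edge $ux$;
\item an edge $xx'$ such that, for some vertex $t\notin N[u]$,
$$
\{u,t\}\subseteq N(x)\subseteq\{u,t\}\cup(N(u)\cap N(t)).
$$
\end{enumerate}
Moreover, if $(J,C)$ is a cut with $v\in C$ and $|J|\geq 2$, then $J$ contains a
reducible edge.
\end{lemma}

\proof We use induction on $d$. Take a sequence of steps from $(I_v,\{v\})$ to
$(\{u\},I_u)$, and let $(J,C)$ be the cut from which the last step is made. Then
$J=\{u\}\cup X$ and $S'=N(u)$. Whether an edge of $J$ is reducible depends only
on $N[J]$. So by Lemmas \ref{equator} and \ref{cut} we may again assume that
$J=I_v$ and $S=\lk v$.

\smallskip\noindent{\bf Case 1:} $X=\{x\}$. The link of $ux$ is $N(x)\cap S'$,
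which is octahedral. An induced 4-cycle through $ux$ would contain an edge $ab$
of $S$ such that neither $u$ nor $x$ is adjacent to both $a$ and $b$. This is
impossible, because $v$ has a non-neighbor in $\lk ab$, and that vertex lies in
$J=\{u,x\}$.

\smallskip\noindent{\bf Case 2:} $|X|\geq 2$. Then $T=\{t\}$, and $X$ is the set
of non-neighbors of $v$ in $\lk t$. Lemma \ref{step}(2) and the bound
$f_0(\lk vt)\geq k-1$ show that $\Phi(X)\leq 0$ in $\lk t$, so $\Phi(X)=0$
there. Hence $X$ contains an edge $xx'$ that is reducible in $\lk t$. For
$d\geq 4$ this is the inductive hypothesis, and for $d=3$ it holds because
$\lk t$ is a cycle of length at least five.

Both $x$ and $x'$ are adjacent to $u$ and $t$, and their other neighbors lie in
$X\cup\lk vt\subseteq N(u)\cap N(t)$. So an induced 4-cycle through $xx'$ would
lie in $\lk t$, and the link of $xx'$ in $\Gamma$ is the suspension of its link
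in $\lk t$. Thus $xx'$ is reducible.

\smallskip
For the last assertion, apply what was just proved to $\widehat J$. This is
allowed by Lemmas \ref{equator} and \ref{cut}.
\endproof

{\medskip\noindent {\it Proof of Theorem \ref{zero}: \ }}
The ``if'' part follows from Lemma \ref{contract}. If $\gamma_2=0$, then Theorem
\ref{lbt} gives $\Phi(I_v)=0$ for all $v$. Either every vertex has exactly one
non-neighbor, and the complex is octahedral, or Lemma \ref{root} provides a
reducible edge. We contract it and repeat.
\endproof

\section{The finiteness theorem}

We now come to the main result.

\begin{theorem}\label{main}
Let $d\geq 3$ and $g\geq 0$ be integers, and put $L=10g+8$. Let $\Delta$ be a
flag normal $(d-1)$-pseudomanifold with $\gamma_2(\Delta)=g$.
\begin{enumerate}
\item If $\Delta$ contains an induced path on $L$ vertices, then it has a
reducible edge.
\item Successive contractions of reducible edges turn $\Delta$ into a flag
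normal pseudomanifold with $\gamma_2=g$ and at most $L^{L^{d-2}}$ vertices.
\item Up to isomorphism, only finitely many minimal flag normal
$(d-1)$-pseudomanifolds have $\gamma_2\leq g$. Up to PL homeomorphism, only
finitely many closed connected PL $(d-1)$-manifolds have a flag PL triangulation
with $\gamma_2\leq g$.
\end{enumerate}
\end{theorem}

The separators of $\Delta$ need not be pseudomanifolds, so Section 4 does not
apply to them directly. We will show that the part of a separator moved by steps
of cost zero always sits inside a pseudomanifold.

Let $S$ be any flag complex, and let $Y\subseteq S$ be connected. Call $Y$ a
{\em cell} of $S$ if its {\em boundary} $N_S(Y)$ is an octahedral $(d-3)$-sphere
and $\widehat Y$, formed in $S$, is a $(d-2)$-pseudomanifold. Call $Y$
{\em closed} if $N_S[Y]$ is a $(d-2)$-pseudomanifold, and {\em tame} if it is a
cell or closed. For tame $Y$, let $\Sigma(Y)$ be $\widehat Y$ in the first case
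and $N_S[Y]$ in the second. Every vertex of a tame set has a
$(d-3)$-pseudomanifold as its link in $S$. On the other hand:
\begin{quote}
$(*)$ \ If $Y$ is a cell and $e\in N_S(Y)$, then the link of $e$ in $N_S[Y]$ is
not a $(d-3)$-pseudomanifold,
\end{quote}
because it is a proper induced subcomplex of the link of $e$ in $\widehat Y$.

Call a step from a cut $(J,C)$ to $(J',C')$ {\em tight} if $\Phi(J')=\Phi(J)$
and $\Phi(C')=\Phi(C)$.

\begin{lemma}\label{tight}
In a tight step, $J=J'\cup X$ and $C'=C\cup T$, and one of $X,T$ is a single
vertex. Moreover, $T$ is a cell of $S$, $X$ is a cell of $S'$, and these two
cells have the same boundary.
\end{lemma}

\proof By Lemma \ref{chain}(1), equality holds in Lemma \ref{step} in both
directions. This gives the first sentence. By symmetry assume that $T=\{t\}$.
Lemma \ref{step}(1), applied to the reverse step, shows that $E=N(t)\cap S$ is
an octahedral sphere. So $\{t\}$ is a cell with boundary $E$. By Lemma
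\ref{step}(2), $X$ is connected and $N_{S'}(X)\subseteq E$. Since $E$ separates
$X$ from $C\cap N(t)$ in $\lk t$, Lemma \ref{cut} shows that $X$ is a cell with
boundary $E$.
\endproof

\begin{lemma}\label{tame}
Let $S$ be a flag complex.
\begin{enumerate}
\item If $Y$ and $Y'$ are tame and $Y\cup Y'$ is connected, then $Y\cup Y'$ is
tame.
\item Let $Y$ be tame, and let $T\subseteq Y$ be a cell. Suppose that $S'$ is
obtained from $S$ by replacing $T$ with a cell $X$ that has the same boundary.
Then $(Y\setminus T)\cup X$ is tame in $S'$ and has the same neighbors as $Y$.
\end{enumerate}
\end{lemma}

\proof All neighborhoods in the proof of Part 1 are taken in $S$. Suppose first
that $Y$ is closed. If $y\in Y'\cap N[Y]$, then the links of $y$ in $N[Y]$ and
in $S$ are nested pseudomanifolds of the same dimension, and so they coincide.
As $Y'$ is connected and meets $N[Y]$, we get $N[Y']\subseteq N[Y]$. Thus
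$Y\cup Y'$ is closed.

So we may assume that $Y$ and $Y'$ are cells, with boundaries $E$ and $E'$, and
that neither contains the other. Then there are vertices $x\in Y\cap E'$ and
$e\in Y'\cap E$. Let $w$ be the added vertex of $\widehat Y$, and let
$Z=N[Y]\setminus N[Y']$. By $(*)$, the vertex $x$ has a neighbor outside
$N[Y']$, so $Z\neq\emptyset$. No edge joins $Z$ to $Y'$, and
$N[Y\cup Y']=Z\cup N[Y']$. After exchanging $Y$ and $Y'$ if necessary, one of
the following cases occurs.

\smallskip\noindent{\bf Case 1:} $E'\subseteq N[Y]$ and $E\subseteq N[Y']$. Then
$Z\subseteq Y$, and in $\widehat Y$ the octahedral sphere $E'$ separates $Z$
from $w$. By Lemma \ref{cut}, $Z$ is a cell with boundary $E'$. So
$N[Y\cup Y']=\widehat Z\,\#\,\widehat{Y'}$, and $Y\cup Y'$ is closed.

\smallskip\noindent{\bf Case 2:} $E'\not\subseteq N[Y]$. Let $\bar x$ be the
antipode of $x$ in $E'$, and let $\Pi=E'\setminus\{x,\bar x\}$. All of $\Pi$ is
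adjacent to $x$, so $\bar x\notin N[Y]$. All of $\Pi$ is also adjacent to
$\bar x$, so $\Pi\subseteq E$. It follows that $E=\Pi\cup\{e,\bar e\}$, where
$\bar e$ is the antipode of $e$.

In $\widehat Y$, the set $\Pi\cup\{x,w\}$ is an octahedral sphere that separates
$Z$ from $e$. By Lemma \ref{cut}, $Z$ is a cell of $\widehat Y$ with this
boundary. In particular $w$ has a neighbor in $Z$, so $Z\cap E=\{\bar e\}$. Form
the connected sum $\Lambda$ of $\widehat Z$ (taken in $\widehat Y$) and
$\widehat{Y'}$, identifying $w$ with $\bar x$. The vertex $\bar x$ has no
neighbor in $Y$, so the pseudomanifold $\Lambda$ is $N[Y\cup Y']$ together with
the edge $\bar x\bar e$.

If this edge belongs to $S$, then $Y\cup Y'$ is closed. If not, then
$N(Y\cup Y')=\Pi\cup\{\bar x,\bar e\}$ is an octahedral sphere. The link of
$\bar x\bar e$ in $\Lambda$ is $\Pi$, so subdividing this edge turns $\Lambda$
into $\widehat{Y\cup Y'}$. Hence $Y\cup Y'$ is a cell.

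\smallskip
For Part 2, note that $\Sigma(Y)\neq N[T]$ by $(*)$. So by Lemma \ref{cut} the
boundary of $T$ splits $\Sigma(Y)$ into $T$ and a second component $R$. The
connected sum $\widehat R\,\#\,\widehat X$ is the pseudomanifold required for
$(Y\setminus T)\cup X$. This set is connected and has the same neighbors as $Y$,
since $X$ is connected and is adjacent to every vertex of the boundary of $T$.
\endproof

Now let $(J_0,C_0),\ldots,(J_r,C_r)$ be a sequence of cuts of $\Delta$ joined by
tight steps. Let $S_l$ be the separators, so that
$S_{l+1}=(S_l\setminus T_l)\cup X_l$. A vertex that leaves the separator never
returns to it. Hence $K=S_0\cap S_r$ is the set of vertices that are never
moved. The next lemma completes any component of the moved part to an extremal
pseudomanifold.

\begin{lemma}\label{model}
Let $M$ be a component of $(S_0\cup\cdots\cup S_r)\setminus K$, and let
$B=N(M)\cap K$. Then $N(M)\subseteq B\cup C_0\cup J_r$, and there is a
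$(d-1)$-pseudomanifold $\Gamma$ with the following properties.
\begin{enumerate}
\item $M\cup B$ induces the same subcomplex in $\Gamma$ and in $\Delta$. The
remaining vertices of $\Gamma$ are two non-adjacent vertices $v,v'$, and
possibly one vertex $w$ with $N(w)=B\cup\{v,v'\}$.
\item A vertex of $M\cup B$ is adjacent to $v$ if and only if it lies in $S_0$,
and to $v'$ if and only if it lies in $S_r$.
\item $\Phi(I_v)=0$ in $\Gamma$.
\end{enumerate}
\end{lemma}

\proof We first show by induction on $l$ that every component of
$S_l\setminus S_0$ is tame in $S_l$. For $l=0$ there is nothing to prove. Let
$Y$ be the union of $T_l$ and of all components of $S_l\setminus S_0$ that meet
$N_{S_l}[T_l]$. By Lemmas \ref{tight} and \ref{tame}, $Y$ is tame, and
$(Y\setminus T_l)\cup X_l$ is a tame component of $S_{l+1}\setminus S_0$. The
other components and their neighborhoods do not change.

In particular, the components of $S_r\setminus K$ are tame. Each step exchanges
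two cells that avoid $K$ and have the same boundary. So the components of
$S_l\setminus K$ and of $S_{l+1}\setminus K$ correspond bijectively, and
corresponding components have the same neighbors in $K$. Applying Lemma
\ref{tame}(2) backwards, we see that all of them are tame.

Suppose that two vertices of $S_0\cup\cdots\cup S_r$ are adjacent. Then they lie
in a common $S_l$, or one lies in $T_l$ and the other in $X_l$ for some $l$;
otherwise some cut would have them on opposite sides. It follows that $M$ is the
union of one sequence $Y_0,\ldots,Y_r$ of corresponding components, with
$Y_l=M\cap S_l$ and $N_{S_l}(Y_l)=B$. By Lemma \ref{tight}, we have
$J_0=J_r\cup\bigcup_lX_l$ and $C_r=C_0\cup\bigcup_lT_l$. Since
$M\subseteq J_0\cup C_r$, this gives $N(M)\subseteq B\cup C_0\cup J_r$.

Put $\Sigma_l=\Sigma(Y_l)$, using the same added vertex $w$ for all $l$ if the
$Y_l$ are cells. From now on consider only the steps with $T_l\subseteq M$; the
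others do not change $\Sigma_l$. For each such step, let $\Lambda_l$ be obtained
from $\Sigma_l\cup\Sigma_{l+1}$ by adding all edges between $T_l$ and $X_l$, a
vertex $v$ with link $\Sigma_l$, and a vertex $v'$ with link $\Sigma_{l+1}$.

We claim that $\Lambda_l$ is a pseudomanifold. By symmetry let $T_l=\{t\}$, and
let $E$ be its boundary. Take the suspension of $\Sigma_l$ with poles $v,v'$,
and subdivide the edge $tv'$. The link of the new vertex is the suspension of
$E$ with poles $t,v'$. Now take the connected sum, along this link, with the
suspension of $\widehat{X_l}$ with poles $t,v'$. The result is $\Lambda_l$.

Let $\Gamma$ be the connected sum of the complexes $\Lambda_l$, where the link
of $v'$ in each is identified with the link of $v$ in the next. Properties 1 and
2 follow from the description of the edges given above. In $\Gamma$, the set
$I_v$ consists of $v'$ and the sets $X_l$. Hence
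\begin{eqnarray*}
\Phi(I_v)&=&f_0(\Sigma_r)-f_0(\Sigma_0)+
\sum_l\big(m_{S_{l+1}}(X_l)+|X_l||T_l|-k|X_l|\big)\\
&=&\sum_l\big(m_{S_{l+1}}(X_l)+|X_l||T_l|-(k-1)|X_l|-|T_l|\big).
\end{eqnarray*}
Each summand in the last line equals $\Phi(J_l)-\Phi(J_{l+1})$, computed in
$\Delta$, and this difference is zero.
\endproof

{\medskip\noindent {\it Proof of Theorem \ref{main}, Part 1: \ }}
Let $p_0,p_1,\ldots,p_{10g+7}$ be an induced path. For $1\leq i\leq 10g+6$, let
$A_i$ be the component of $\Delta-N[\{p_0,\ldots,p_{i-1}\}]$ that contains
$p_{i+1}$, and let $D_i$ be the component of $\Delta-N[A_i]$ that contains
$p_0$. Then $(A_i,D_i)$ is a cut. The vertices before $p_i$ lie in $D_i$, the
vertices after $p_i$ lie in $A_i$, and $p_i$ lies in the separator. Also,
$(A_{i+1},D_{i+1})\preceq(A_i,D_i)$.

By Lemma \ref{chain}, the integers $\Phi(A_i)-\Phi(D_i)$ are non-increasing in
$i$ and lie between $-g$ and $g$. Among the $2g+2$ indices $1,6,\ldots,10g+6$,
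two consecutive ones, $i$ and $i+5$, therefore give the same value. So
$(A_i,D_i)$ is joined to $(A_{i+5},D_{i+5})$ by a sequence of steps, all of
which are tight. We use the notation of Lemma \ref{model} for this sequence.

The vertex $p_i$ lies in $S_0\cap C_r$, and $p_{i+1},\ldots,p_{i+4}$ lie in
$J_0\cap C_r$. So these five vertices are moved, and they belong to one
component $M$. Let $\Gamma$ be the pseudomanifold that the lemma attaches to
$M$. Call a vertex of $\Gamma$ {\em inner} if it lies outside $N[v]\cup N[v']$.
Inner vertices lie in $J_0\cap C_r$, so they have the same neighbors in $\Gamma$
and in $\Delta$. The vertices $p_{i+1},\ldots,p_{i+4}$ are inner, and $p_i$ is
adjacent to $v$.

\smallskip\noindent{\bf Claim:} if $u$ is inner and the edge $ux$ is reducible
in $\Gamma$, then it is reducible in $\Delta$.

The two links of $ux$ coincide. Suppose that $u,x,a,b$ is an induced 4-cycle of
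$\Delta$. Then $x,b\in M\cup B$. Since the cycle does not lie in $\Gamma$, we
have $a\notin M\cup B$. If $a\in J_r$, then $x,b\in S_r$, and $u,x,v',b$ is an
induced 4-cycle of $\Gamma$. If $a\notin J_r$, then each of $x,b$ either lies in
$B$, or lies in $M$, in which case $a\in C_0$. Either way $x,b\in S_0$, and
$u,x,v,b$ is an induced 4-cycle of $\Gamma$. Both outcomes are contradictions,
and the claim follows.

\smallskip
It remains to find a reducible edge of $\Gamma$ with an inner endpoint. Apply
Lemma \ref{root} with $u=p_{i+1}$. An edge of the first kind will do, so suppose
that the lemma gives an edge $xx'$ of the second kind. Then $x\in I_v$, and
$x\neq v'$ because $x$ is adjacent to $u$. We are done if $x$ is inner, so
assume that $x$ is adjacent to $v'$. As $v'\notin N[u]$, the vertex $t$ in Lemma
\ref{root} must be $v'$. Hence $u$ is the only inner neighbor of $x$.

It follows that the path $v,p_i,u,x,v'$ avoids $N[\{p_{i+3},p_{i+4}\}]$. Let $C$
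be the component of $\Gamma-N[\{p_{i+3},p_{i+4}\}]$ containing this path, and
let $J$ be the component of $\Gamma-N[C]$ containing $p_{i+3}$ and $p_{i+4}$.
Then $(J,C)$ is a cut with $v,v'\in C$, so all vertices of $J$ are inner. By the
last assertion of Lemma \ref{root}, $J$ contains a reducible edge.
\endproof

{\medskip\noindent {\it Proof of Theorem \ref{main}, Parts 2 and 3: \ }}
Contract reducible edges for as long as possible. By Lemma \ref{contract} and
Part 1, we reach a pseudomanifold with $\gamma_2=g$ and with no induced path on
$L$ vertices. We show by induction on $d\geq 2$ that a $(d-1)$-pseudomanifold
without such a path has at most $L^{L^{d-2}}$ vertices. A cycle has at most $L$.
For $d\geq 3$, the vertex links are induced subcomplexes, so all degrees are at
most $F=L^{L^{d-3}}$. Shortest paths are induced, so the diameter is at most
$L-2$. Thus there are at most $1+F+\cdots+F^{L-2}\leq F^L$ vertices. This proves
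Part 2.

A minimal complex has no reducible edge, so the first statement of Part 3
follows from Part 2 and Theorem \ref{lbt}. For the second, recall from
\cite[Theorem 1.4]{NevoVK} that contracting an edge $xy$ of a PL triangulation
of a closed manifold preserves the PL type if $\lk x\cap\lk y=\lk xy$. This
condition holds in every flag complex. For an edge in no induced 4-cycle, the
contracted complex is flag \cite[proof of Corollary 6.2]{LN}, and so it is
$\Delta/xy$. Now apply Part 2.
\endproof

We end with three remarks.

\smallskip\noindent{\bf 1.} The linear dependence on $g$ in Part 1 is best
possible. For $g\geq 1$, take the join of a 5-cycle and a $(g+4)$-cycle, and
suspend it $d-4$ times. The resulting sphere has $\gamma_2=g$, has no reducible
edge, and contains an induced path on $g+3$ vertices.

\smallskip\noindent{\bf 2.} Contracting a reducible edge lowers the
$h$-polynomial by $t(1+t)^{d-2}$. Hence the $f$-vectors of flag normal
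$(d-1)$-pseudomanifolds with a given $\gamma_2$ lie on finitely many parallel
rays. For a flag 3-sphere, $\gamma_2/16$ is the Euler characteristic of the
associated right-angled Coxeter group \cite{DO}. So only finitely many minimal
flag 3-spheres give the same Euler characteristic.

\smallskip\noindent{\bf 3.} The bound in Part 2 is probably very far from the
truth, and we have not been able to prove a linear one. Is there an absolute
constant $c$ such that every flag normal $(d-1)$-pseudomanifold without
reducible edges satisfies $f_0-2d\leq c\,\gamma_2$? By Theorem \ref{zero} this
holds when $\gamma_2=0$.

\end{document}
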